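# Shock-free resolution of discontinuities in multi-dimensional gas dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the full Euler equations of an ideal gas with $1<\gamma<3$, in any dimension, with data that jump across an arbitrary smooth compact hypersurface. We prove that the jump is resolved by a solution obeying an Oleinik-type bound if and only if an algebraic condition holds pointwise on the hypersurface. No smallness, symmetry, irrotationality or compatibility of derivatives is assumed. The rarefaction waves may have zero strength along part of the interface, and a vacuum may open along another part. The solution is unique among entropy solutions. In particular, we solve, locally in time, the problem of a gas released into vacuum from an arbitrary smooth bounded domain. For $\gamma=1+2/d$ we also obtain global solutions.

## 1. Results

### 1.1 Setting

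Let $d\ge2$, $1<\gamma<3$ and $a=(\gamma-1)/2\in(0,1)$. The Euler equations are
$$\partial_t\rho+\operatorname{div}(\rho v)=0,\quad \partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\nabla p=0,\quad \partial_tE+\operatorname{div}((E+p)v)=0, \tag{1}$$
where $p=\rho^\gamma e^S/\gamma$ and $E=\frac12\rho|v|^2+p/(\gamma-1)$. Following [MUK], put
$$\theta=e^{S/(2\gamma)},\qquad \sigma=(\rho\theta^2)^a/a,\qquad U=(\sigma,v,\theta).$$
The sound speed is $c=a\sigma\theta$, and the equations become
$$\mathcal N(U):=\partial_tU+A(U,\nabla)U=0, \tag{2}$$
$$A(U,\xi)=(v\cdot\xi)I+\sigma B(\theta,\xi),\qquad B(\theta,\xi)(\sigma',v',\theta')=a\,(\xi\cdot v',\ \theta^2\sigma'\xi,\ 0).$$
The matrix $\operatorname{diag}(\theta^2,I,1)$ symmetrizes (2), even at vacuum. The eigenvalues are $\lambda_0=v\cdot\xi$ and $\lambda_\pm=v\cdot\xi\pm c|\xi|$, with spectral projections $\Pi_0,\Pi_\pm$. Every locally Lipschitz solution of (2) with $\sigma\ge0$ and $\theta>0$ solves (1).

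**Data.** Let $\Gamma\subset\mathbb R^d$ be a smooth compact hypersurface, possibly disconnected, with unit normal $n$. Write $[f]=f_+-f_-$, where $n$ points to the $+$ side. We call $U_0$ *piecewise smooth* if, on each component of $\mathbb R^d\setminus\Gamma$:

- $U_0$ is smooth up to the boundary and bounded with all its derivatives, and $\inf\theta_0>0$;
- either $\inf\sigma_0>0$ (gas) or $\sigma_0\equiv0$ (vacuum).

Every component of $\Gamma$ has gas on at least one side. At a gas–vacuum interface $n$ points into the vacuum. In the vacuum $v_0$ and $\theta_0$ have no physical meaning, and we choose them so that $[\theta_0]=0$ and $[v_0]=\theta_0\sigma_-n$.

The algebraic condition is
$$[\theta_0]=0,\qquad [v_0]\parallel n,\qquad [v_0]\cdot n\ \ge\ \frac{2}{\gamma-1}\,\big|[c_0]\big|\qquad\text{on }\Gamma. \tag{R}$$
It says that the planar Riemann problem at each point of $\Gamma$ has no entropy jump, no slip and no shock. It is no restriction at a gas–vacuum interface. Under (R), let $v_\tau$ be the common tangential velocity on $\Gamma$, and set
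$$b_-=v_-\cdot n+\theta_0\sigma_-,\qquad b_+=v_+\cdot n-\theta_0\sigma_+,\qquad g=\frac{b_--b_+}{2\theta_0}.$$
The inequality in (R) is equivalent to $g\le\min(\sigma_-,\sigma_+)$.

**Solutions.** An *expansive solution* is a locally Lipschitz solution of (2) on $(0,T]\times\mathbb R^d$ that tends to $U_0$ in $L^1_{loc}$ as $t\to0$, has $\sigma\ge0$, has $\sigma$, $\theta$, $1/\theta$ and $|v|/(1+|x|)$ bounded, and satisfies
$$|\nabla\theta|\le C,\qquad \mathcal M(U):=\begin{pmatrix}\operatorname{div}v&\theta\nabla\sigma^T\\ \theta\nabla\sigma&\frac12(\nabla v+\nabla v^T)\end{pmatrix}\ge -C\,I. \tag{3}$$
For one-dimensional flow the matrix bound reads $v_x\pm\theta\sigma_x\ge-C$. This is Oleinik's condition: it permits centered rarefactions and forbids shocks.

An *entropy solution* is a measurable $(\rho,v,\theta)$ with $0\le\rho\le C$, $0<\theta\le C$ and $|v|\le C(1+|x|)$ that satisfies, in the weak sense including the initial data, the mass and momentum equations and
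$$\partial_tE+\operatorname{div}((E+p)v)\le0,\qquad \partial_t(\rho\theta)+\operatorname{div}(\rho\theta v)\ge0 .$$
Here $-\rho\theta$ is one of Harten's convex entropies [Ht]. Across a shock, the last inequality says that $S$ increases. Taking $\theta\equiv1$ gives the usual entropy solutions of the isentropic system, so the results below cover that system too.

### 1.2 Theorems

**Theorem 1.** *Piecewise smooth data launch an expansive solution on some interval $(0,T]$ if and only if (R) holds. In that case there is one with the following properties.*

*(a) $|\nabla_{t,x}U|\le C/t$, and the vorticity is bounded.*

*(b) Near $\Gamma$ write $x=y+t(v_\tau(y)+s\,n(y))$ with $y\in\Gamma$. For bounded $s$, $U$ differs by $O(t)$ from the solution of the planar Riemann problem at $y$, evaluated at speed $s$. A gas–gas interface emits two fans. Over $\{g>0\}$ they are separated by gas. Over $\{g\le0\}$ they are separated by a vacuum, which is exactly the set $b_-(y)\le s\le b_+(y)$. The solution is smooth away from the boundaries of the fans and one material hypersurface in the intermediate gas.*

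*(c) Every entropy solution with the same data has the same density, and the same velocity and entropy where the density is positive.*

A *material* hypersurface is one made of particle paths. Proposition 9 adds a stability estimate to (c).

**Corollary 2 (release into vacuum).** *Let $\Omega$ be any smooth bounded domain. Let $\rho_0,v_0,S_0$ be smooth on $\overline\Omega$, with $\rho_0>0$ on $\overline\Omega$ and $\rho_0=0$ outside. Then (1) has a unique entropy solution for a short time. It is locally Lipschitz for $t>0$, and the boundary of the gas is exactly*
$$\Big\{y+t\Big(v_0(y)+\frac{2c_0(y)}{\gamma-1}n(y)\Big):y\in\partial\Omega\Big\}.$$

**Theorem 3 (global solutions).** *Let $\gamma=1+2/d$. Let the data be piecewise smooth, satisfy (R), and have compactly supported density. For all sufficiently large $\Lambda$, the data $(\rho_0,v_0+\Lambda x,S_0)$ launch an expansive solution for all $t>0$. It is unique among entropy solutions. The rescaled density $(1+\Lambda t)^d\rho(t,(1+\Lambda t)x)$ converges uniformly, at rate $O(1/t)$, to a Lipschitz limit.*

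Theorem 3 includes the monatomic gas in three dimensions and the shallow-water dam break on a dry bed in two.

### 1.3 Previous work

Majda [Ma] posed the existence and structure of multi-dimensional rarefaction fronts for the physical equations as an open problem. Alinhac [Al] constructed a single non-degenerate rarefaction wave for general systems, under high-order compatibility conditions on the data. Combinations of waves are surveyed in [CL]. Analytic data were treated in [Hb, BD], and symmetric flows in [GB, Zh].

The strongest results I know for smooth, non-symmetric Riemann data of rarefaction type are the following. All three concern small perturbations of planar constant states, for isentropic flow in two dimensions.

- Luo and Yu [LY1, LY2] construct two non-degenerate rarefaction waves for irrotational flow away from vacuum.
- Jia and Luo [JL1] allow vorticity, under compatibility conditions of high order. They also treat patterns containing a shock or a vortex sheet.
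- Jia and Luo [JL2] construct two fans separated everywhere by vacuum, for $\gamma\in(1,1.3]\cup\{7/5,5/3\}$. They announce a sequel for $\gamma\le5/3$.

Theorem 1 treats the full system, in all dimensions, for large data, curved interfaces and all $\gamma\in(1,3)$, with no condition on derivatives. Moreover, (R) is a closed condition, so the wave pattern may change along $\Gamma$: either wave may vanish on part of $\Gamma$, and $g$ may change sign. This has no one-dimensional analogue and cannot be reached by perturbing a non-degenerate planar pattern.

Global expanding flows were known for densities that vanish continuously [Se, Gr, HJ, SS]. To my knowledge, Theorem 3 gives the first without symmetry that start from a density jump. It follows from Theorem 1 by the projective symmetry used in [Se].

For uniqueness I use the relative entropy method of Dafermos and DiPerna [Da, Di]. It was applied to planar rarefactions in [CC, FKV], and under one-sided Lipschitz bounds in [FGJ, GJ].

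I work with $C^\infty$ data and do not obtain the estimates without derivative loss of [LY1, JL1]. Shocks and vortex sheets are not treated.

### 1.4 Method and conventions

As in [LY2], we construct the fans, cut them along characteristic surfaces, and solve a Goursat problem in between. There are three main steps.

1. In a logarithmic variable attached to the vacuum front, a whole fan solves a Fuchsian symmetric system with uniformly bounded coefficients (§3).
2. In the Goursat problem the vorticity generally jumps across an unknown surface. We handle this with tangential estimates in Lagrangian coordinates (§§4–5).
3. Where the intermediate density degenerates, Galilean and scaling invariance reduce the problem to a bounded family of non-degenerate ones (§6).

We also use Alinhac's approximate solutions and good unknown [Al], and Rendall's reduction of characteristic problems to Cauchy problems [Re], which appears in [JL1] as well.

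We use the standard theory of symmetrizable hyperbolic systems [Ka, Ma]. Data in $C_b^\infty$ (all derivatives bounded) have a smooth local solution with finite propagation speed. It continues as long as it stays in a compact set of states and its $C^1$ norm stays bounded.

A function is *flat* on a set if all its derivatives vanish there. On unbounded domains, "flat at $t=0$" means that each derivative is $O(t^N)$ uniformly, for every $N$. Borel's lemma realizes any formal series as the Taylor series of a smooth function. It can be applied so that families bounded in $C^\infty$ give families bounded in $C^\infty$. The time $T$ will be decreased finitely many times.

## 2. Improving an approximate solution at a characteristic boundary

Consider
$$P(W)=t\partial_tW+\mathbb A\,\partial_zW+t\sum_i\mathbb B^i\partial_{y^i}W+G,$$
with coefficients smooth in $(t,z,y,W)$. The variable $y$ ranges over a compact manifold, or over a ball that we may shrink slightly.

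**Lemma 4.** *Let $W$ be smooth, with $P(W)$ flat at $t=0$. Suppose that on $z=0$ the matrix $\mathbb A$, evaluated at $W$, has a simple eigenvalue $0$, with smooth eigenvector $e$ and spectral projection $\Pi$, and that $\Pi P(W)=0$ there. Then for small $T$ there is a smooth $R$, flat at $t=0$, zero on $z=0$, and supported in any prescribed neighbourhood of $z=0$, such that $P(W+R)$ is flat both at $t=0$ and at $z=0$.*

*Proof.* First consider the scalar equation
$$t\kappa'=p_0+p_1\kappa+p_2\kappa^2, \tag{4}$$
with coefficients smooth in $t$ and in parameters, and $p_0$ flat at $t=0$. Fix $N>1+2\sup|p_1|$. For small $T$, the map
$$\kappa\mapsto\int_0^t(p_0+p_1\kappa+p_2\kappa^2)\,\frac{dt'}{t'}$$
is a contraction on the unit ball of the norm $\sup t^{-N}|\kappa|$. If $p_2=0$, it is a contraction on the whole space without decreasing $T$. The fixed point depends smoothly on the parameters. Gronwall's inequality, applied to (4) and its derivatives, shows that it is flat.

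Now suppose that $P(W)=z^jF_j+O(z^{j+1})$ with $\Pi F_j=0$. This holds for $j=0$. Add $z^{j+1}(w+\kappa e)$ to $W$, where $w(t,y)$ is the solution of $(j+1)\mathbb Aw=-F_j$, $\Pi w=0$, which is flat at $t=0$. This removes the term of order $j$.

The condition $\Pi F_{j+1}=0$ on the next coefficient is an equation (4) for $\kappa$ along the vector field $\partial_t+\sum\beta^i\partial_{y^i}$, where $\Pi\mathbb B^ie=\beta^ie$. This field does not depend on $j$. Terms quadratic in the correction are $O(z^{2j+1})$, so $p_2=0$ for $j\ge1$. Hence all corrections exist on a common domain. Borel's lemma in $z$ gives $R$. ∎

The construction is uniform for families bounded in $C^\infty$ with a uniform spectral gap.

## 3. A fan that reaches vacuum

Near a component of $\Gamma$, and for small $t$, use the coordinates $(t,\ell,y)$ given by
$$x=y+t\,v_\tau(y)+\ell\,n(y),\qquad\text{and put } s=\ell/t .$$
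Suppose there is gas on the $-$ side. Extend its data smoothly across $\Gamma$ and let $\bar U$ be the resulting smooth solution. The $\lambda_-$-characteristic surface of $\bar U$ issuing from $\Gamma$ is the *head* of the fan. It has the form $s=h(t,y)$, with $h$ smooth and $h(0,\cdot)=v_-\cdot n-a\theta_0\sigma_-$.

Write $b=b_-$ and define
$$V=v_\tau+bn,\qquad U^\infty(y)=(0,V,\theta_0),\qquad k=b-h,\qquad r=\frac{b-s}{k},\qquad z=\log r .$$
Then $k(0,\cdot)=(1+a)\theta_0\sigma_->0$. The head is $r=1$. The surface $r=0$ consists of the lines $x=y+tV(y)$. Put $e_\pm=(1,\pm\theta_0n,0)$ and $W_0=\sigma_-e_-$.

**Proposition 5.** *For small $T$ there is $W\in C_b^\infty([0,T]\times\mathbb R_z\times\Gamma)$, equal to $W_0$ at $t=0$, such that*
$$U=U^\infty(y)+r\,W(t,\log r,y)$$
*solves (2) for $t>0$ and $0<r\le1$, and equals $\bar U$ at $r=1$.*

*Proof.* **Step 1: the equation for $W$.** Write $W=(W^\sigma,W^v,W^\theta)$ and
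$$\mathcal A(W,\xi)=(W^v\cdot\xi)I+W^\sigma B(\theta_0+rW^\theta,\xi).$$
Then $\mathcal N(U)=D^\infty U+r\mathcal A(W,\nabla)U$, where $D^\infty=\partial_t+V(y)\cdot\nabla$. In the coordinates $(t,\ell,y)$ we have $D^\infty=\partial_t+b\partial_\ell$. Therefore
$$D^\infty y=0,\qquad \frac{tD^\infty r}{r}=-1-\frac{tk_t}{k},\qquad t\nabla r=\frac{t\nabla b-\nabla\ell-tr\nabla k}{k}.$$
Since $\ell=t(b-rk)$, the vectors $t\nabla r$ and $\nabla y^i$ are smooth in $(t,r,y)$ up to $t=0$ and $r=0$. At $t=0$ we have $t\nabla r=-n/k$. We obtain
$$\frac tr\,\mathcal N(U)=P(W):=t\partial_tW+\mathbb A(W)(\partial_z+1)W+t\sum_i\mathcal A(W,\nabla y^i)\big(\partial_iU^\infty+r\,\partial_iW\big),$$
$$\mathbb A(W)=-(1+tk_t/k)I+\mathcal A(W,t\nabla r).$$
This system is symmetrizable. Its coefficients are smooth in $(t,e^z,y,W)$, so they are bounded with all derivatives as $z\to-\infty$.

Let $\bar W(t,y)$ be the value of $\bar U-U^\infty$ on the head, so that $\bar W(0,\cdot)=W_0$. Because the head is characteristic, $\mathbb A(\bar W)$ has at $z=0$ the eigenvalues
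$$0,\qquad -c|t\nabla r|,\qquad -2c|t\nabla r|, \tag{5}$$
and $0$ is simple. Let $\Pi$ be its spectral projection. For any $W$ with trace $\bar W$, the value of $\Pi P(W)$ on $z=0$ depends only on that trace. Since $\bar U$ is a solution,
$$W|_{z=0}=\bar W\quad\Longrightarrow\quad \Pi P(W)|_{z=0}=0. \tag{6}$$

**Step 2: a formal solution.** Let $\mu=a/(1+a)$. At $t=0$,
$$\mathbb A(W_0)=-\mu I-\frac{B(\theta_0,n)}{(1+a)\theta_0}.$$
This matrix acts as $0$ on $e_-$, as $-\mu$ on $\ker B(\theta_0,n)$, and as $-2\mu$ on $e_+$. In particular $P(W_0)=O(t)$. The derivative of $\mathbb A$ with respect to $W$, at $t=0$ and $W=W_0$, satisfies
$$(\mathbb A'w)W_0=\frac{a\theta_0w^\sigma-w^v\cdot n}{k}\,W_0-\frac{2a\theta_0\sigma_-^2\,r\,w^\theta}{k}\,(0,n,0).$$
In particular $(\mathbb A'e_-)W_0=e_-$.

Seek a series $\sum t^jW_j(z,y)$ on $z\le0$. For $j\geq1$ write $W_j=w_c+w_+e_++w_-e_-$ with $w_c\in\ker B(\theta_0,n)$. The equation at order $t^j$ is triangular:
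$$(j-\mu-\mu\partial_z)w_c=F_c,\qquad (j-2\mu-2\mu\partial_z)w_+=F_+,\qquad (j+1)w_-=F_- .$$
Here $F_c$ depends only on $W_0,\dots,W_{j-1}$. The term $F_+$ depends also on $w_c$, and $F_-$ depends also on $w_c$ and $w_+$. Each right side is in $C_b^\infty$ if the quantities it depends on are.

The first two equations have the form $\partial_zw=\beta w-F$. The solution is
$$w(z)=e^{\beta z}w(0)+\int_z^0e^{\beta(z-z')}F(z')\,dz' .$$
We have $\beta>0$ because $2\mu<1\le j$; the inequality $2\mu<1$ is exactly $\gamma<3$. Hence $w\in C_b^\infty$ on $z\le0$.

Choose $w_c(0)$ and $w_+(0)$ to match the Taylor coefficient of $\bar W$. The last component then matches automatically. Indeed, by induction the partial sum $W^{(j)}$ has trace $\bar W+\epsilon(y)t^je_-+O(t^{j+1})$. By (6) and the formula for $\mathbb A'$,
$$\Pi P(W^{(j)})|_{z=0}=(j+1)\,\epsilon\, t^je_-+O(t^{j+1}).$$
Since $P(W^{(j)})=O(t^{j+1})$, we get $\epsilon=0$.

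Sum the series by Borel's lemma, and add a function flat at $t=0$ to make the trace exactly $\bar W$. By (6), Lemma 4 applies. We obtain $W^{ap}\in C_b^\infty$ with trace $\bar W$ such that $P(W^{ap})$ is flat at $t=0$ and at $z=0$.

**Step 3: an exact solution.** Extend the coefficients to $z>0$, replacing $e^z$ by a positive $C_b^\infty$ extension. Extend $W^{ap}$ in $C_b^\infty$, keeping $W^{ap}=W_0$ at $t=0$. The function $F=\mathbf 1_{z\le0}P(W^{ap})$ is smooth and flat at $t=0$.

Multiply $F$ by cutoffs in $t/\delta$ and $\delta z$ to obtain $F_\delta$, supported in $\{t\ge\delta,\ z\ge-2/\delta\}$. Solve
$$P(W^{ap}+R)=P(W^{ap})-F_\delta,\qquad R=0\ \text{ for }t\le\delta .$$
In the time variable $\log t$, this is a symmetrizable hyperbolic system for $R$ with uniformly bounded smooth coefficients. Apart from $F_\delta$, its zeroth-order term vanishes at $R=0$.

Let $\|R\|_m^2$ be the supremum over $z_0$ of the squared $H^m(\mathbb R\times\Gamma)$ norm with weight $e^{-\langle z-z_0\rangle}$. As long as $\|R\|_{C^1}$ is below a fixed small constant, the energy estimate and Moser's inequalities give
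$$\|R(t)\|_m^2\le C_m\int_0^t\big(\|R\|_m^2+\|F_\delta\|_m^2\big)\frac{dt'}{t'} .$$
Hence, for all $m$ and $N$, uniformly in $\delta$,
$$\|R(t)\|_m^2\le C_m\int_0^t(t/t')^{C_m}\|F_\delta(t')\|_m^2\,\frac{dt'}{t'}\le C_{m,N}\,t^N .$$
One value $m>d/2+1$ closes the $C^1$ bound on an interval $[0,T]$ independent of $\delta$. All the other estimates then hold on that interval, and the equation bounds the time derivatives. A subsequence converges as $\delta\to0$ to a solution $R$ with source $F$, and $R$ is flat at $t=0$.

On $z\ge0$ we have $F=0$. There the principal part of $P$, with coefficients evaluated at $W^{ap}$, applied to $R$ is $O(|R|)$. Let $I(t)$ be the symmetrized $L^2$ energy of $R$ on $z\ge0$, with weight $e^{-z}$. By (5), the boundary term at $z=0$ is nonpositive, so $tI'\le CI$. Since $I$ is flat at $t=0$, it vanishes. Thus $W=W^{ap}+R$ has trace $\bar W$ and solves $P(W)=0$ on $z\le0$. ∎

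Since $(\partial_z+1)W=W_0+O(t)$, we have, uniformly on $0<r\le1$,
$$\nabla v=\frac{n\otimes n}{(1+a)t}+O(1),\qquad \theta\nabla\sigma=-\frac{n}{(1+a)t}+O(1),\qquad \nabla\theta=O(1). \tag{7}$$
The singular part of $\mathcal M(U)$ is a positive multiple of $(1,-n)\otimes(1,-n)$, so (3) holds in the fan. Also, $\sigma$ is comparable to $r$.

Reversing $n$ gives the fan for gas on the $+$ side. There $s=b_++k_+r$.

## 4. Weak discontinuities carried by the fluid

The next result belongs to the theory of gradient waves and stratified solutions [Me, CGM]. We prove the version we need. Write $x=(x_1,x')$ and work on a torus $\mathbb T^d$.

Let $U^{ap}$ be continuous on $[0,T_0]\times\mathbb T^d$, with $\sigma^{ap}$ and $\theta^{ap}$ positive. Assume that:

- $U^{ap}$ is smooth up to the boundary on each side of a smooth material hypersurface $\Sigma$, given at $t=0$ by $x_1=\psi_0(x')$;
- $\nabla\sigma^{ap}$ and $\operatorname{div}v^{ap}$ are continuous across $\Sigma$.

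Let $F$ be continuous, smooth up to the boundary on each side of $\Sigma$, and flat at $t=0$. Let $\alpha^{ap}$ be transported by $v^{ap}$, with initial value $(x_1-\psi_0(x'),x')$. Define $f$ by
$$f(t,\alpha^{ap})=\mathcal N(U^{ap})-F .$$

**Proposition 6.** *The system*
$$\mathcal N(U)=f(t,\alpha),\qquad \partial_t\alpha+v\cdot\nabla\alpha=0, \tag{8}$$
*with the initial data of $(U^{ap},\alpha^{ap})$, has a Lipschitz solution on some interval $[0,T]$. The map $\alpha(t,\cdot)$ is bi-Lipschitz, and the solution is smooth up to the boundary on each side of the smooth hypersurface $\{\alpha_1=0\}$. The time and the Lipschitz bounds are uniform for families that are bounded in piecewise $C^\infty$ and have $\sigma^{ap},\theta^{ap}$ bounded below.*

*Proof.* Let $X(t,\cdot)$ be the inverse of $\alpha(t,\cdot)$, and regard $Q=(X-\alpha,U)$ as a function of $(t,\alpha)$. With $\nabla_x=(\nabla X)^{-T}\nabla_\alpha$, system (8) becomes
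$$X_t=v,\qquad U_t+\sigma B(\theta,\nabla_x)U=f. \tag{9}$$
In this proof $\partial_i=\partial_{\alpha_i}$, and $Z$ denotes any of $\partial_t,\partial_2,\dots,\partial_d$.

**Step 1: regularization.** Let $Q^{ap}_\varepsilon=\eta_\varepsilon*Q^{ap}$, mollified in $\alpha_1$ only. Put $J=\det\nabla X$. Each of $J$, $J\nabla_x\sigma$ and $J\operatorname{div}_xv$ is a sum of Jacobian determinants. It therefore has the form $K(Q)=\mathcal P(ZQ)\,\partial_1(X,U)$, with $\mathcal P$ a polynomial.

For $Q^{ap}$ these three quantities are continuous, by our assumptions and the identity $J_t=J\operatorname{div}_xv$. Moreover,
$$K(Q^{ap}_\varepsilon)-\eta_\varepsilon*K(Q^{ap})=\int\eta_\varepsilon(\alpha_1-\varsigma)\big\{\mathcal P(ZQ^{ap}_\varepsilon(\alpha_1))-\mathcal P(ZQ^{ap}(\varsigma))\big\}\,\partial_1(X^{ap},U^{ap})(\varsigma)\,d\varsigma .$$
Every $Z$-derivative of the expression in braces is $O(\varepsilon)$ on the support of the integrand, and is $O(1)$ after one derivative in $\alpha_1$. So every $Z^\beta K(Q^{ap}_\varepsilon)$ is Lipschitz, uniformly in $\varepsilon$.

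Define $f_\varepsilon$ as the left side of the second equation in (9), evaluated at $Q^{ap}_\varepsilon$, minus $\eta_\varepsilon*F$. Then every $Z^\beta f_\varepsilon$ is uniformly Lipschitz. Also $f_\varepsilon\to f$ uniformly, and smoothly away from $\alpha_1=0$.

With forcing $f_\varepsilon$ and data $Q^{ap}_\varepsilon(0)$, the symmetrizable system (8) has a smooth local solution. Since $F$ is flat, this solution has the same Taylor series at $t=0$ as $Q^{ap}_\varepsilon$. We now estimate it uniformly, dropping the index $\varepsilon$.

**Step 2: normal derivatives.** For $j\ge2$ let $\omega_j=\partial_1v\cdot\partial_jX-\partial_jv\cdot\partial_1X$, and put
$$Y=(\partial_1X,\partial_1\theta,\omega_2,\dots,\omega_d).$$
By (9),
$$\nabla_x\sigma=\frac{f^v-v_t}{a\theta^2\sigma},\qquad \operatorname{div}_xv=\frac{f^\sigma-\sigma_t}{a\sigma}. \tag{10}$$
The first identity gives $\partial_1\sigma$. The second gives $\nabla_x\alpha_1\cdot\partial_1v$, and $\omega_j$ gives $\partial_jX\cdot\partial_1v$. The vectors $\nabla_x\alpha_1,\partial_2X,\dots,\partial_dX$ form a basis, so these determine $\partial_1v$.

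Next, $\partial_t\partial_1X=\partial_1v$, $\partial_t\partial_1\theta=\partial_1f^\theta$, and
$$\partial_t\omega_j=\partial_1f^v\cdot\partial_jX-\partial_jf^v\cdot\partial_1X-2a\theta\sigma\,(\partial_1\theta\,\partial_j\sigma-\partial_j\theta\,\partial_1\sigma).$$
Consequently there are functions $\Psi$ and $\Phi$, smooth while $\sigma,\theta,J>0$, such that
$$\partial_1Q=\Psi(Y,U,ZQ,f),\qquad \partial_tY=\Phi(Y,U,ZQ,f,\nabla f). \tag{11}$$

**Step 3: tangential estimates.** Define
$$\mathsf H_m=\sum_{|\beta|\le m}\|Z^\beta Q\|_{2}+\sum_{|\beta|\le m-1}\|Z^\beta Y\|_{2},\qquad \mathsf L_j=\sum_{|\beta|\le j+1}\|Z^\beta Q\|_\infty+\sum_{|\beta|\le j}\|Z^\beta Y\|_\infty .$$
All of these are uniformly bounded at $t=0$. Take $m\ge2$ and $j=\lfloor m/2\rfloor$. By (11), $\nabla Z^\beta Q$ is bounded in $L^\infty$ by $C(\mathsf L_j)$ for $|\beta|\le j$, and in $L^2$ by $C(\mathsf L_j)(1+\mathsf H_m)$ for $|\beta|\le m-1$. Call a term *controlled* if it satisfies this last $L^2$ bound.

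For $1\le|\beta|\le m$, use the good unknown $\dot U=Z^\beta U-Z^\beta X\cdot\nabla_xU$. For each component $u$ of $U$,
$$Z^\beta\nabla_xu=\nabla_x\dot u+(Z^\beta X\cdot\nabla_x)\nabla_xu+\mathcal R .$$
Here $\mathcal R$ is a sum of smooth functions of $\nabla X$ times products of factors $\nabla Z^{\beta_i}Q$, with $|\beta_i|\le m-1$ and $\sum|\beta_i|\le m$. At most one factor has $|\beta_i|>j$, so $\mathcal R$ is controlled.

When this identity is used in (9), second derivatives occur only as $\nabla_x\nabla_x\sigma$ and $\nabla_x\operatorname{div}_xv$. By (10), both are bounded by $C(\mathsf L_1)$. Hence
$$\partial_t\dot U+\sigma B(\theta,\nabla_x)\dot U\quad\text{is controlled.}$$
So are $\partial_tQ$, $\partial_tZ^\beta X=Z^\beta v$, and $\partial_tZ^{\beta'}Y$ for $|\beta'|\le m-1$.

In $\mathsf H_m$, replace each $\|Z^\beta U\|_2$ with $\beta\ne0$ by the symmetrized $L^2(J\,d\alpha)$ norm of $\dot U$. The result $\tilde{\mathsf H}_m$ satisfies $1+\tilde{\mathsf H}_m\approx1+\mathsf H_m$, with constants $C(\mathsf L_0)$. Integration by parts in $x$ gives
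$$\frac{d}{dt}\tilde{\mathsf H}_m\le C(\mathsf L_{\lfloor m/2\rfloor})(1+\tilde{\mathsf H}_m). \tag{12}$$

The inequality $\|u\|_\infty\le C\sum_{|\beta|\le d}(\|Z^\beta u\|_2+\|\partial_1Z^\beta u\|_2)$ yields
$$\|Z^\beta Q\|_\infty\le C(\mathsf L_j)(1+\mathsf H_m)\qquad\text{for }|\beta|\le m-1-d. \tag{13}$$
Take $m=2d+6$ and $j=d+3$. Then (11) and (13) give $\frac d{dt}\mathsf L_j\le C(\mathsf L_j)(1+\tilde{\mathsf H}_m)$. Together with (12), this bounds both quantities on a uniform interval $[0,T]$. For small $T$, the quantities $\sigma$, $\theta$ and $\nabla X$ stay close to their initial values. The $C^1$ norm is bounded, so the smooth solution exists on all of $[0,T]$.

Larger $m$ are handled by induction on the same interval. By (13) at level $m-1$, the $Q$-part of $\mathsf L_{\lfloor m/2\rfloor}$ is bounded. The $Y$-part is then bounded by differentiating (11), which gives a linear equation for the highest derivative. Now (12) bounds $\mathsf H_m$.

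**Step 4: the limit.** Along a subsequence, every $Z^\beta Q$ converges uniformly to a Lipschitz function. By (11) and Gronwall's inequality, $Y$ and $\partial_1Q$ converge locally uniformly away from $\alpha_1=0$. So the limit satisfies (9) and (11).

Suppose that all $Z^\beta Q$ lie in $W^{i,\infty}$ on one side of $\alpha_1=0$, which is known for $i=1$. The ordinary differential equation in (11) has smooth initial values there, so all $Z^\beta Y$ lie in $W^{i,\infty}$. The first identity in (11) then puts all $Z^\beta Q$ in $W^{i+1,\infty}$. By induction, $Q$ is smooth on each side. ∎

## 5. The Goursat problem

On a graph $x_1=\psi(t,x')$, let $u$ be the trace of $U$ and let $\nu=(1,-\nabla\psi)$. Then
$$\mathcal N(U)=\mathcal T(u)+\big(A(u,\nu)-\psi_t\big)\partial_1U,\qquad \mathcal T(u):=\partial_tu+A(u,(0,\nabla_{x'}))u . \tag{14}$$
We call $(\psi,u)$ *$\pm$-characteristic data* if $\psi_t=\lambda_\pm(u,\nu)$ and $\Pi_\pm\mathcal T(u)=0$. By (14), the trace of a smooth solution on a $\lambda_\pm$-characteristic surface has this property.

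**Proposition 7.** *Let $(\psi_\pm,u_\pm)$ be smooth $\pm$-characteristic data on $[0,T_0]\times\{|x'|\le4\}$, with $\sigma,\theta>0$. Suppose that $\psi_+=\psi_-=:\psi_0$ and $u_+=u_-=:u_*$ at $t=0$. Then (2) has a Lipschitz solution with traces $u_\pm$ in the wedge*
$$\psi_-\le x_1\le\psi_+,\qquad |x'|\le2,\qquad 0\le t\le T .$$
*It is smooth up to the boundary on each side of the material hypersurface issuing from the edge $\{t=0,\ x_1=\psi_0\}$. The time and the Lipschitz bound are uniform for families that are bounded in $C^\infty$ and have $\sigma,\theta$ bounded below.*

*Proof.* Let $H_\pm=\{x_1=\psi_\pm\}$ and $\xi=x_1-\psi_0(x')$. Let $\Lambda_-<\Lambda_0<\Lambda_+$ be the eigenvalues of $A_*=A(u_*,(1,-\nabla\psi_0))$. To first order in $t$, the surface $H_\pm$ is $\xi=\Lambda_\pm t$.

**Step 1: Taylor series at the edge.** We construct two series $U^-$ and $U^+$ in $(t,\xi)$, with coefficients smooth in $x'$. Let $\Sigma=\{x_1=\phi\}$ be the material surface of $U^-$ issuing from the edge. To first order it is $\xi=\Lambda_0t$. Suppose that
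$$\mathcal N(U^\pm)=O(|(t,\xi)|^{j-1}),\qquad U^\pm-u_\pm=O(t^j)\text{ on }H_\pm,\qquad U^+-U^-=O(t^j)\text{ on }\Sigma .$$
For $j=1$ this holds with $U^\pm=u_*$.

Add to $U^\pm$ homogeneous polynomials $w^\pm$ of degree $j$. This moves $\Sigma$ by $O(t^{j+1})$. To leading order, it changes $\mathcal N(U^\pm)$ by $(\partial_t+A_*\partial_\xi)w^\pm$, so we can cancel the leading error. The component $\Pi_iw^\pm$ remains free up to a multiple of $(\xi-\Lambda_it)^j$. Its value can therefore be prescribed on any one ray other than $\xi=\Lambda_it$. Use this freedom as follows.

- On $H_-$, match the $\Pi_0$ and $\Pi_+$ components of $U^-$ with those of $u_-$.
- On $H_+$, match the $\Pi_0$ and $\Pi_-$ components of $U^+$ with those of $u_+$.
- On $\Sigma$, choose $\Pi_+w^+$ and $\Pi_-w^-$ so that the $\Pi_\pm$ components of $U^+$ and $U^-$ match.

On each of the three surfaces, two traces $u'$ and $u$ now differ by $t^j\epsilon+O(t^{j+1})$. Here $u=u_\pm$ on $H_\pm$, and $u=U^-|_\Sigma$ on $\Sigma$. The surface is $\lambda_i$-characteristic for $u$, with $i=\pm$ or $i=0$ respectively, and $\epsilon$ lies in the range of $\Pi_i$ at $t=0$.

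Evaluate $\Pi_i$ at $(u,\nu)$. By (14), both $\Pi_i\mathcal T(u)$ and $\Pi_i\mathcal T(u')$ are $O(t^j)$. Their difference is $jt^{j-1}\epsilon+O(t^j)$. Hence $\epsilon=0$, which completes the induction.

Borel's lemma gives smooth $U^\pm$ such that $\mathcal N(U^\pm)$ is flat at the edge and the three mismatches are flat at $t=0$.

**Step 2: corrections.** All corrections in this step are flat at $t=0$.

Subtract from $U^+$ the trace of $U^+-U^-$ on $\Sigma$, so that the two agree there. By (14), the function $\Delta=(I-\Pi_0)\partial_1(U^+-U^-)|_\Sigma$ is flat. Subtract $(x_1-\phi)\Delta$ from $U^+$. Now $\nabla\sigma$ and $\operatorname{div}v$ also agree on $\Sigma$.

Near $H_\pm$ use the variable $z=(x_1-\psi_\pm)/t$. Then $t\mathcal N$ has the form in §2, with $\mathbb A=A(U,\nu)-\partial_t\psi_\pm-z$. First make the trace exactly $u_\pm$, and then apply Lemma 4. Both corrections can be supported in a range of $z$ so small that they avoid $\Sigma$ for $t>0$. Being flat at $t=0$, they are smooth in $(t,x)$. Now $\mathcal N(U^\pm)$ is flat on $H_\pm$.

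Extend $U^-$ and $\psi_0$ to a large torus, and extend $\Sigma$ as a material surface. Set
$$U^{ap}=U^-+\chi_1\mathbf 1_{x_1>\phi}\,(U^+-U^-),$$
where the cutoff $\chi_1$ is supported near the edge and equals one near its part $|x'|\le3$. Let $F=\chi_2(x')\,\mathcal N(U^{ap})$ between $H_-$ and $H_+$, and $F=0$ elsewhere. Here $\chi_2=1$ on $|x'|\le5/2$ and $\chi_2$ is supported in $|x'|<3$. These satisfy the assumptions of Proposition 6, uniformly for bounded families.

**Step 3: identification.** Let $(U,\alpha)$ be the solution from Proposition 6. Outside the wedge, $(U^{ap},\alpha^{ap})$ also solves (8). Estimate the difference in $L^2$, with the principal part evaluated at $U^{ap}$, on the regions
$$\{\pm(x_1-\psi_\pm)\ge0,\quad |x-x_*|\le\delta-Mt\}.$$
Here $x_*$ is on the edge with $|x_*'|\le5/2$, $\delta$ is small and $M$ is large. The boundary terms on $H_\pm$ have the favourable sign, because $\lambda_\pm$ are the extreme eigenvalues. So the two solutions agree in these regions. In particular $U=u_\pm$ on $H_\pm$.

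Now let $x$ lie inside the wedge, with $|x'|\le2$. The point $\tilde x$ defined by $\alpha^{ap}(t,\tilde x)=\alpha(t,x)$ is within $O(t)$ of $x$. It cannot lie outside the wedge, since $\alpha=\alpha^{ap}$ there and $\alpha(t,\cdot)$ is injective. Hence
$$f(t,\alpha(t,x))=(\mathcal N(U^{ap})-F)(t,\tilde x)=0,$$
and $U$ solves (2) in the wedge. ∎

## 6. Construction of the solution

Assume (R). On each component of $\mathbb R^d\setminus\Gamma$, use the smooth solution of an extension of the data, up to the heads of the fans.

In an initial vacuum region this solution has $\sigma=0$ and straight particle paths. By our choice of $v_0$ and $\theta_0$ there, it equals $U^\infty$ on the lines $y+tV(y)$. So it joins the fan of Proposition 5 continuously at $r=0$. This completes the construction at gas–vacuum interfaces.

Consider a gas–gas component of $\Gamma$, with its two complete fans. Let $\Gamma^+=\{g>0\}$. Over $\Gamma^+$ the fans overlap and must be cut.

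### 6.1 The tails

**Lemma 8.** *For small $T$, each fan contains a characteristic surface $r=r_*(t,y)$, $y\in\Gamma^+$, of the same family as its head, such that*
$$r_*=\frac{g}{\sigma_\pm}(1+O(t)),\qquad r_*\le1,\qquad |\partial_t^j\partial_y^\beta r_*|\le C_{j,\beta}\,g^{1-|\beta|}.$$

*Proof.* Consider the $-$ fan. The characteristic equation is
$$\frac{t\,\partial_tr_*}{r_*}=-1-\frac{tk_t}{k}+W^v\cdot\xi+a\theta W^\sigma|\xi|,\qquad \xi=t\nabla r-t\sum_i\partial_ir_*\nabla y^i .$$
For $r_*>1$ we use the extensions made in §3. At $t=0$ the right side equals $-1+(1+a)\theta_0\sigma_-/k=0$, whatever the values of $r_*$ and $\partial_yr_*$. Dividing by $t$ gives a regular Hamilton–Jacobi equation,
$$\partial_tr_*=r_*\,\mathcal G(t,\log r_*,y,\partial_yr_*),\qquad r_*(0,\cdot)=g/\sigma_- .$$
The function $\mathcal G$ is bounded with all derivatives when its last argument is bounded.

For $y_0\in\Gamma^+$ put $\lambda=\varepsilon_0g(y_0)$. Fix $\varepsilon_0$ so small that, within distance $10\lambda$ of $y_0$, the function $g$ varies by a factor at most $2$ and $\Gamma$ is a graph of small slope. In local coordinates set $y=y_0+\lambda\hat y$ and $r_*=\lambda\hat r$. Then
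$$\partial_t\hat r=\hat r\,\mathcal G(t,\log\lambda+\log\hat r,\ y_0+\lambda\hat y,\ \partial_{\hat y}\hat r).$$
These equations and their initial values are bounded in $C^\infty$, and $\hat r(0,\cdot)$ is bounded below, uniformly in $y_0$. The method of characteristics gives solutions for a uniform time, and they agree on overlaps. This proves the first and third estimates.

Since the head is characteristic, $\mathcal G(t,0,y,0)=0$. So $\zeta=\log r_*$ satisfies a linear equation $\zeta_t=p_1\zeta+r_*\,p_2\cdot\partial_y\zeta$ with bounded $p_1,p_2$. Its characteristics have speed $O(g)$ and stay in $\Gamma^+$. By (R), $\zeta\le0$ initially. Hence $\zeta\le0$ for $t\le T$. ∎

We call these surfaces the *tails* and write them as $s=\varphi_\pm(t,y)$. Then
$$\varphi_\pm=b_\pm\pm(1+a)\theta_0g\,(1+O(t)),\qquad \varphi_+-\varphi_-=2a\theta_0g\,(1+O(t))>0 .$$
On $\{g\le0\}$ put $\varphi_\pm=b_\pm$. The functions $\varphi_-\le\varphi_+$ are then continuous on $[0,T]\times\Gamma$.

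Use the $-$ fan between its head and $s=\varphi_-$. Use the $+$ fan between $s=\varphi_+$ and its head. It remains to fill the region $\varphi_-\le s\le\varphi_+$.

### 6.2 The cavity

Over $\{g\le0\}$ set
$$U=(0,\ v_\tau(y)+s\,n(y),\ \theta_0(y)),\qquad b_-\le s\le b_+ .$$
This solves (2), since its particle paths are the lines on which $(s,y)$ is constant. It matches both fans. It satisfies (3), because $\nabla v=n\otimes n/t+O(1)$.

### 6.3 The intermediate gas

For $y_0\in\Gamma^+$ let $\lambda=\varepsilon_0g(y_0)$ as above, and let $V_\pm=v_\tau+b_\pm n$. Rotate so that $n(y_0)$ is the first coordinate vector. System (2) is invariant under
$$\hat x=\frac{x-y_0-tV_-(y_0)}{\lambda},\qquad \hat U=\Big(\frac\sigma\lambda,\ \frac{v-V_-(y_0)}{\lambda},\ \theta\Big), \tag{15}$$
with $t$ unchanged.

The tails, and the values of $U$ on them, are
$$x=y+tV_\pm(y)\pm t\,k_\pm r_*\,n(y),\qquad U=U^\infty_\pm(y)+r_*W_\pm(t,\log r_*,y).$$
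We have $V_+-V_-=-2\theta_0gn$ and $W_\pm\in C_b^\infty$. By Lemma 8, the rescaled $\hat x$ and $\hat U$ are therefore bounded in $C^\infty$ as functions of $(t,\hat y)$, uniformly in $y_0$. Also, $\hat\sigma$ is bounded below. For a uniform time, the rescaled tails are thus graphs over $|\hat x'|\le4$ that carry characteristic data. At $t=0$ both tails carry the same state,
$$\big(g,\ v_\tau+\tfrac12(b_-+b_+)n,\ \theta_0\big).$$

Proposition 7 applies, with a time $T$ **independent of $y_0$**. Between the tails we have $\hat x=(y-y_0)/\lambda+O(t)$. So for small $T$ the resulting solution covers the part of the intermediate region where $|y-y_0|\le3\lambda/2$. We keep it on $|y-y_0|<\lambda$.

Two such patches that overlap have comparable scales $\lambda$, and their frames differ by a velocity $O(\lambda)$. Their solutions have the same traces on both tails. Estimate their difference in $L^2$, in rescaled variables, on the part of the wedge inside a shrinking ball. There is no contribution from the tails or from $t=0$. So the solutions agree on the overlap, for a uniformly small $T$. This defines $U$ over all of $\Gamma^+$.

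Undoing (15) gives $|\nabla\sigma|+|\nabla v|\le C$ in this region. We also need $|\nabla\theta|\le C$. A particle that is not on the material surface issuing from $\Gamma^+$ enters the region through a tail. There $\nabla\theta$ is determined by the trace of $\theta$ and the transport equation, so it equals its value in the fan, which is bounded. Afterwards it obeys $(\partial_t+v\cdot\nabla)\nabla\theta=-(\nabla v)^T\nabla\theta$, so it stays bounded. We conclude that in the intermediate gas
$$|\nabla_{t,x}U|\le C,\qquad |U-U^\infty_-(y)|\le Cg(y). \tag{16}$$

### 6.4 Gluing

Let $\mathcal Z=\{g(y)=0,\ s=b_-(y)\}$. This is a closed set of measure zero in $\{t>0\}$. Away from $\mathcal Z$, the function $U$ is locally made of finitely many Lipschitz pieces that agree on their common boundaries. So it is locally Lipschitz there, with $|\nabla_{t,x}U|\le C/t$.

By (16) and the formulas for the fans and the cavity, $U-U^\infty_-(y)$ is continuous and vanishes on $\mathcal Z$. A continuous function that vanishes on a closed set, and is locally Lipschitz with bounded gradient off that set, is locally Lipschitz with the same bound. Hence $U$ is locally Lipschitz for $t>0$. No regularity of the set $\{g=0\}$ is needed.

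Equations (2) and (3) hold on each piece, and therefore almost everywhere. The solution is bounded and tends to $U_0$ off $\Gamma$. Statements (a) and (b) of Theorem 1 follow from (7), (16), $W=W_0+O(t)$ and the formulas for $\varphi_\pm$. Since $\theta$ is transported, isentropic data give an isentropic solution.

**Remark.** Suppose that $v_-\cdot n+\theta_-\sigma_-<v_+\cdot n-\theta_+\sigma_+$ on a whole gas–gas component. Then the two complete fans are disjoint for small $t$, whatever the slip and the entropy jump. Putting $\rho=0$ between them gives an entropy solution. The construction is local near $\Gamma$ and works equally on $\mathbb R\times\mathbb T^{d-1}$. It therefore gives local existence for the configuration of [JL2], for every $\gamma\in(1,3)$. Uniqueness is not claimed when (R) fails.

## 7. Necessity, uniqueness and global solutions

### 7.1 Necessity of (R)

Let $U$ be an expansive solution. Since $|\nabla\theta|\le C$, we have $[\theta_0]=0$. We may also replace $\theta\nabla\sigma$ by $\nabla(\theta\sigma)$ in (3). The inequality is then linear in $(\theta\sigma,v)$, so it passes to $t=0$ in distributions. Its singular part on $\Gamma$ gives
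$$\begin{pmatrix}[v_0]\cdot n&\theta_0[\sigma_0]\,n^T\\ \theta_0[\sigma_0]\,n&\frac12([v_0]\otimes n+n\otimes[v_0])\end{pmatrix}\ge0 .$$
For a tangent vector $\tau$, the diagonal entry in the direction $(0,\tau)$ vanishes. So the corresponding row vanishes, which gives $[v_0]\cdot\tau=0$. The remaining $2\times2$ block gives $[v_0]\cdot n\ge\theta_0|[\sigma_0]|$. This is (R).

### 7.2 Uniqueness

Let $\bar U$ be an expansive solution and $(\rho,v,\theta)$ an entropy solution. Put
$$q=\rho\theta^2,\qquad e(q)=\frac{q^\gamma}{\gamma(\gamma-1)},\qquad e(q|\bar q)=e(q)-e(\bar q)-e'(\bar q)(q-\bar q),$$
$$w=v-\bar v,\qquad \zeta=a\bar\sigma(\theta-\bar\theta),\qquad \mathcal E=\frac12\rho|w|^2+\frac1{2a}\rho\zeta^2+e(q|\bar q).$$

**Proposition 9.** *There is a constant $C$ such that, for all $L>0$ and almost all $t\le T$,*
$$\int_{|x|\le L}\mathcal E(t)\,dx\le e^{Ct}\int_{|x|\le(1+L)e^{Ct}}\mathcal E(0)\,dx .$$

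*Proof.* Let $H=e'(\bar q)=a\bar\sigma^2/2$. Expanding the squares gives
$$\mathcal E=E-\rho v\cdot\bar v+\rho\big(\tfrac12|\bar v|^2+H\bar\theta^2\big)-2H\bar\theta\,\rho\theta+\bar p. \tag{17}$$
Let $D=\partial_t+v\cdot\nabla$ and $\mathcal F=\mathcal Ev+(p-\bar p)w$. For $t>0$ the coefficients in (17) are locally Lipschitz, so they can be used in the weak formulation. Since $H\bar\theta\ge0$, we get
$$\partial_t\mathcal E+\operatorname{div}\mathcal F\le-\rho w\cdot D\bar v-(p+2a\bar p)\operatorname{div}\bar v+\rho D(H\bar\theta^2)-2\rho\theta D(H\bar\theta).$$
By (2),
$$D\bar v=w\cdot\nabla\bar v-\bar\theta^2\nabla H,\qquad DH=w\cdot\nabla H-2aH\operatorname{div}\bar v,\qquad D\bar\theta=w\cdot\nabla\bar\theta .$$
After substitution, the right side becomes
$$-\rho\,(\zeta,w)\cdot\mathcal M(\bar U)(\zeta,w)-2a\,e(q|\bar q)\operatorname{div}\bar v-\rho\bar\sigma\zeta\,w\cdot\nabla\bar\theta .$$
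By (3), this is at most $C\mathcal E$. No lower bound on either density is used.

Next, $|\mathcal F|\le C(1+|x|)\mathcal E$. Indeed, if $q\le\bar q/2$ then $|p-\bar p|\le Ce(q|\bar q)$. Otherwise
$$|p-\bar p|^2\le Cq^\gamma e(q|\bar q)\le C\rho\,e(q|\bar q).$$

Integrate from time $\delta$ over a ball whose radius shrinks at speed $C(1+|x|)$, apply Gronwall's inequality, and let $\delta\to0$. The coefficients in (17) are locally bounded and converge in $L^1_{loc}$. The weak formulation shows that $\rho$ and $\rho v$ converge weakly to their initial values. It also shows that, against nonnegative test functions, $\limsup E\le E|_{t=0}$ and $\liminf\rho\theta\ge\rho\theta|_{t=0}$. So in the limit the term at time $\delta$ is bounded by the initial one. ∎

If the data agree, then $\mathcal E=0$, and so $q=\bar q$. Where $\bar q=0$, this gives $\rho=0$. Where $\bar q>0$, we get $v=\bar v$, $\theta=\bar\theta$ and $\rho=\bar\rho$. This completes the proof of Theorem 1. Corollary 2 is the case in which every interface is a gas–vacuum interface.

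### 7.3 Proof of Theorem 3

Here $ad=1$. Let $U$ be the solution of Theorem 1 on $(0,T]$, and let $\Lambda>1/T$. With $R=1+\Lambda t$, define
$$\tilde\sigma=\frac{\sigma}{R},\qquad \tilde v=\frac{\Lambda x+v}{R},\qquad \tilde\theta=\theta,$$
where $U$ is evaluated at $(t/R,x/R)$. Since $t/R<1/\Lambda<T$, this is defined for all $t>0$.

On functions of $(t/R,x/R)$, the operator $\partial_t+\tilde v\cdot\nabla$ acts as $R^{-2}$ times the material derivative of $U$. It follows that $\tilde U$ solves (2). The only additional terms occur in the equation for $\tilde\sigma$, and they sum to $(ad-1)\Lambda\sigma/R^2=0$.

The data of $\tilde U$ are $(\sigma_0,v_0+\Lambda x,\theta_0)$, and
$$\mathcal M(\tilde U)=\frac{\Lambda}{R}\operatorname{diag}(d,I)+\frac1{R^2}\mathcal M(U).$$
So $\tilde U$ is expansive, and Proposition 9 gives uniqueness.

Finally, $R^d\tilde\rho(t,Rx)=\rho(t/R,x)$. Since $t/R=1/\Lambda-O(1/t)$ and $\rho$ is Lipschitz near time $1/\Lambda$, this converges uniformly to $\rho(1/\Lambda,x)$ at rate $O(1/t)$. ∎
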